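\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ov}{\overline}

\title{Reflection positivity and the dimension of Ising-decorated planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We show that planar maps decorated with the Ising model, or with any
  unitary Fortuin--Kasteleyn model, are reflection positive in the
  direction of the graph distance. The proof is combinatorial: we cut
  the map along a random Voronoi interface and sum over all boundary
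  conditions. In particular, the distance-dependent two-point function
  is the moment sequence of a positive measure.

  Combining this positivity with the recently established scaling
  limit of these maps, we obtain an explicit upper bound on the
  Hausdorff dimension of Liouville quantum gravity at every unitary
  minimal central charge. The bound is an equality for the Brownian
  sphere.

  For the critical Ising model it reads
  $d\leq \frac3{11}(7+\sqrt{71})=4.20713\ldots$, which disproves the
  value $4.2122\ldots$ predicted by Watabiki in 1993. We deduce that
  Watabiki's formula fails at every central charge between $1/2$
  and~$1$.
\end{abstract}

\section{Introduction}

\paragraph{Context and motivations.}

Since the solution of the Ising model on random planar
maps~\cite{BK}, its generating functions have been computed for more
and more boundary conditions: monochromatic, Dobrushin,
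mixed~\cite{Eynard,BEL} and alternating~\cite{BC,BCE}. One reason for
this effort, recalled by Bouttier and Carrance in the conclusion
of~\cite{BC}, is geometric. The boundary of a ball for the graph
distance carries a complicated word of spins, so that the study of
distances seems to require a control of general boundary conditions.

The first quantity at stake is the fractal dimension. Critical Ising
maps belong to the universality class of Liouville quantum gravity
(LQG) with parameter $\gamma=\sqrt3$. For Fortuin--Kasteleyn (FK)
maps, which include the critical Ising model on the vertices of
general maps, the convergence of distances was recently proved
in~\cite{OAI}. The limiting metric was constructed in~\cite{DDDF,GM}
for all $\gamma\in(0,2)$. Its Hausdorff dimension $d_\gamma$ is a
continuous increasing function of $\gamma$~\cite{DG,GPkpz}, whose only
known value is $d_{\sqrt{8/3}}=4$. Watabiki~\cite{Wat} predicted that
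it equals
\begin{equation}
  \label{eq:wat}
  d^{\mathrm{W}}_\gamma=1+\frac{\gamma^2}4+\frac14\sqrt{(4+\gamma^2)^2+16\gamma^2}.
\end{equation}

Ding and Goswami~\cite{DGos} disproved~\eqref{eq:wat} for sufficiently
small $\gamma$. Simulations at negative central charge~\cite{BB}
favour the guess $d_\gamma^{\mathrm{DG}}=2+\gamma^2/2+\gamma/\sqrt6$
of Ding and Gwynne~\cite{DG}. For the Ising and Potts models, the
question has to our knowledge remained open. The bounds of Gwynne and
Pfeffer~\cite{GP}, of which a refinement is given in~\cite{Imp}, are
compatible with both formulas. So is the numerical estimate
$d_{\sqrt3}=4.217\pm0.006$ of~\cite{AB13}, within two standard errors.

In this paper we do not compute the generating function for a general
boundary word. We only use the fact that the sum over all words is a
scalar product. This leads to an inequality on distances which is
strong enough to decide the question.

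The inequality is a form of the reflection positivity of Osterwalder
and Schrader~\cite{OS}. It was suggested to us by the physics
literature, where geodesic distance is treated as a time~\cite{IK} and
is identified with the time of the stochastic quantization of a matrix
model~\cite{JR}. For small weights, generating functions of maps with
two boundaries are limits of covariances of random
matrices~\cite{GMS}, which gives a related positivity. Our proof is
direct. It uses Voronoi cells, a familiar tool for maps
since~\cite{Mie}, and exponential edge lengths as in~\cite{AB16}.

\paragraph{Main results.}

Fix an integer $m\geq2$ and set
\begin{equation}
  \label{eq:param}
  \delta:=2\cos\frac{\pi}{m+1},\qquad \gamma^2:=\frac{4m}{m+1},\qquad
  Q:=\frac2\gamma+\frac\gamma2,\qquad \xi:=\frac{\gamma}{d_\gamma}.
\end{equation}
The central charge $25-6Q^2$ is then $1-\frac6{m(m+1)}$. The values
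$m=2,3,5$ correspond respectively to pure gravity, to the Ising model
and to the three-state Potts model.

\begin{thm}
  \label{thm:main}
  For every integer $m\geq2$ and $\gamma^2=4m/(m+1)$, we have
  \begin{equation}
    \label{eq:main}
    \xi Q+\frac{\xi^2}2\geq\frac{11}{12},
    \qquad\text{that is,}\qquad
    d_\gamma\leq\frac{12+3\gamma^2+\sqrt{144+138\gamma^2+9\gamma^4}}{11}.
  \end{equation}
\end{thm}

For $m=2$ the right-hand side is exactly $4$. Letting $m\to\infty$
shows that the bound also holds for $d_2:=\lim_{\gamma\to2}d_\gamma$.

\begin{cor}
  \label{cor:wat}
  The dimensions for the critical Ising and three-state Potts models
  satisfy
  \begin{equation}
    d_{\sqrt3}\leq\frac{3(7+\sqrt{71})}{11},\qquad
    d_{\sqrt{10/3}}\leq 2+\frac8{\sqrt{11}}.
  \end{equation}
  Moreover, $d_\gamma<d_\gamma^{\mathrm W}$ for every
  $\gamma\in[\sqrt3,2]$.
\end{cor}

Table~\ref{tab} gives numerical values. We do not prove a matching
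lower bound, but we note that in the Ising case our bound exceeds
$d^{\mathrm{DG}}_\gamma$ by less than $3\cdot10^{-5}$.

\begin{table}[h]
  \centering
  \begin{tabular}{lccccc}
    \hline
    & $\gamma^2$ & Bounds of~\cite{GP} & $d_\gamma^{\mathrm W}$ & Bound~\eqref{eq:main} & $d_\gamma^{\mathrm{DG}}$\\
    \hline
    Ising & $3$ & $[4.1892,\,4.2156]$ & $4.2122$ & $4.20714$ & $4.20711$\\
    Three-state Potts & $10/3$ & $[4.3817,\,4.4264]$ & $4.4207$ & $4.41210$ & $4.41202$\\
    Central charge $1$ & $4$ & $[4.7748,\,4.8362]$ & $4.8284$ & $4.81662$ & $4.81650$\\
    \hline
  \end{tabular}
  \caption{Bounds and predictions for $d_\gamma$. Bounds are rounded outwards.}
  \label{tab}
\end{table}

We now turn to the combinatorial side. For a planar map $M$ with
vertex set $V$ and edge set $E$, the \emph{FK partition function} with
parameter $q=\delta^2$ is
\begin{equation}
  Z(M):=\sum_{\omega\subset E}\delta^{\ell(\omega)},
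\end{equation}
where $\ell(\omega)$ is the number of loops separating the clusters of
$\omega$ from the dual clusters. For $m=3$, this is the partition
function of the critical Ising model:
\begin{equation}
  \label{eq:ising}
  Z(M)=2^{-|V|/2}\sum_{\sigma\in\{\circ,\bullet\}^V}
  (1+\sqrt2)^{\#\{\text{monochromatic edges}\}}.
\end{equation}
Let $Z_n$ be the sum of $Z(M)$ over rooted planar maps with $n$ edges,
and let $t_c$ be the radius of convergence of $\sum_n Z_nt^n$. The
simplest instance of our positivity result is the following.

\begin{thm}
  \label{thm:moment}
  Let $m\geq2$ and $0<t<t_c$. Consider the two-point function
  \begin{equation}
    G_r:=\sum_M\frac{t^{|E|}Z(M)}{|\Aut M|}\,
    \#\{(x,y)\in V^2: d(x,y)\geq r+2\},
  \end{equation}
  where the sum is over unrooted planar maps and $d$ is the graph
  distance. Then there is a finite positive measure $\nu$ on $[-1,1]$
  such that $G_r=\int s^r\,\nu(ds)$ for all $r\geq0$.
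\end{thm}

Theorem~\ref{thm:moment} and its generalization,
Theorem~\ref{thm:rp}, do not use any scaling limit. The passage to
Theorem~\ref{thm:main} relies on the preprint~\cite{OAI}, and goes as
follows. We replace the two marked vertices by two self-avoiding
loops. Positivity implies that the law of their distance has a
nonincreasing density, so that the loops come within distance
$\varepsilon$ without meeting with probability at least of order
$\varepsilon$. In the continuum, this probability is controlled by a
Brownian intersection exponent, through a KPZ computation in the
spirit of~\cite{Dup}. Comparing the two estimates
gives~\eqref{eq:main}.

\paragraph{Outline.}

Section~\ref{sec:rem} collects the known results that we use.
Reflection positivity is proved in Section~\ref{sec:rp}, together with
Theorem~\ref{thm:moment}. We apply it to self-avoiding loops in
Section~\ref{sec:loops}. Section~\ref{sec:pinch} contains the
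continuum estimate, and the proofs of Theorem~\ref{thm:main} and
Corollary~\ref{cor:wat}. Open questions are listed in
Section~\ref{sec:conc}, and Appendix~\ref{sec:mesh} proves an
auxiliary lemma on the conformal embedding.

\section{Reminders on decorated maps and their scaling limit}
\label{sec:rem}

We write $B(z,r)$ for Euclidean discs and $|z|_+:=\max(|z|,1)$. The
letter $C$ denotes constants which may change from line to line.

\paragraph{Tiled surfaces.}

A \emph{tile} is a quadrilateral of area one, made of four equilateral
triangles glued around a common vertex. Its corners are alternately
called \emph{primal} and \emph{dual}. A \emph{tiled sphere} (resp.\
\emph{tiled disc}) is an oriented sphere (resp.\ closed disc) obtained
by gluing tiles side to side, respecting the types of the corners. It
is a Riemann surface with an area measure, and we denote by $|S|$ the
number of tiles of such a surface $S$.

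By Tutte's bijection with quadrangulations, we identify planar maps
having $n\geq1$ edges with tiled spheres having $n$ tiles. The
vertices of the map are the primal corners, and each tile carries one
edge, which joins its two primal corners. A subset $\omega$ of edges
selects, in each tile, one of the two ways of joining the midpoints of
the sides by two disjoint arcs. These arcs form the $\ell(\omega)$
loops.

Let $S_n$ be a random rooted map with $n$ edges, of law
$Z(\cdot)/Z_n$. Gwynne and Sun~\cite{GS} proved that
\begin{equation}
  \label{eq:Zn}
  Z_n=t_c^{-n}\,n^{-1-4/\gamma^2+o(1)}.
\end{equation}

\paragraph{The quantum sphere.}

The unit-area $\gamma$-quantum sphere, once embedded in the Riemann
sphere $\hat\C$, carries an atomless probability measure $\mu$ of full
support, and a length metric $D$ which induces the usual topology.
Both are covariant under changes of embedding~\cite{GMcov}. We state
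the part of the main theorem of~\cite{OAI} that we need, in the form
given by Skorokhod's representation.

\begin{thm}[\cite{OAI}]
  \label{thm:oai}
  There are deterministic numbers $a_n\to\infty$, conformal
  isomorphisms $\phi_n:S_n\to\hat\C$, and a coupling with an embedded
  unit-area $\gamma$-quantum sphere, such that almost surely the image
  under $\phi_n$ of the normalized area measure converges weakly to
  $\mu$, and
  \begin{equation}
    \max_{u,v}\left|a_n^{-1}d(u,v)-D(\phi_n(u),\phi_n(v))\right|\to0,
  \end{equation}
  the maximum being over pairs of primal vertices.
\end{thm}

The following complement is derived from it in
Appendix~\ref{sec:mesh}.

\begin{lem}
  \label{lem:mesh}
  The largest spherical diameter of the image of a tile under $\phi_n$
  tends to $0$ in probability.
\end{lem}

Let $h$ be the whole-plane Gaussian free field with covariance
$\log\frac{|z|_+|w|_+}{|z-w|}$, and set
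\begin{equation}
  \label{eq:htilde}
  \tilde h(z):=h(z)-\gamma\log|z|-\gamma\log|z-1|+(3\gamma-2Q)\log|z|_+.
\end{equation}

\begin{prop}[{\cite[Theorem~1.1 and Section~2.2]{AHS}}]
  \label{prop:ahs}
  Sample three independent points from $\mu$ and send them to
  $0,1,\infty$. Up to a random additive constant, the field of the
  quantum sphere then has the law of $\tilde h$, weighted by a
  constant times $\mu_{\tilde h}(\C)^{2Q/\gamma-3}$, where
  $\mu_{\tilde h}$ is the quantum area measure. All negative moments
  of $\mu_{\tilde h}(\C)$ are finite.
\end{prop}

Since $\gamma^2>2$, the exponent $2Q/\gamma-3$ is negative, and the
weight has moments of all positive orders.

We use three properties of the LQG metric $D_h$, for which we refer
to~\cite{GM} and~\cite[Proposition~3.1]{DFGPS}. Here $h_r(z)$ is the
average of $h$ on $\partial B(z,r)$.
\begin{enumerate}
\item[(M1)] Adding a function $f$ to the field multiplies the length
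  element by $e^{\xi f}$.
\item[(M2)] The metric
  $r^{-\xi Q}e^{-\xi h_r(z)}D_h(z+r\,\cdot,z+r\,\cdot)$ has the law of
  $D_h$.
\item[(M3)] The $D_h$-length of the shortest crossing of a fixed
  annulus, or of a fixed rectangle, has moments of all positive and
  negative orders.
\end{enumerate}

\paragraph{Self-avoiding loops.}

Werner~\cite{Wer} constructed a measure on the simple loops of every
Riemann surface. It is invariant under conformal and anticonformal
maps, and its restriction to the loops contained in an open subset is
the measure of that subset. In $\C$, it is the image of the Brownian
loop measure $\Lambda$ of~\cite{LW} under the map taking a loop to its
outer boundary. On a sphere, we view it as a measure $W$ on Jordan
domains, by counting each loop once with each of its two sides.

We need two exponents computed by Lawler, Schramm and
Werner~\cite{LSW1,LSW2}. Let $X_1,\ldots,X_4$ be independent Brownian
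paths, started uniformly on the unit circle and stopped on
$\partial B(0,\rho)$. As $\rho\to\infty$,
\begin{align}
  \PP\big((X_1\cup X_2)\cap(X_3\cup X_4)=\emptyset\big)&=\rho^{-35/12+o(1)},
  \label{eq:inter}\\
  \PP\big(X_1\text{ does not disconnect }B(0,1)\text{ from }\infty\big)&=\rho^{-1/4+o(1)}.
  \label{eq:disc}
\end{align}

\section{Reflection positivity for maps with two marked regions}
\label{sec:rp}

The \emph{tile graph} of a tiled surface has one node per tile, and
one link per pair of glued sides. A \emph{region} is a nonempty set of
tiles which is connected in this graph.

A \emph{local weight} $f$ assigns a real number $f(S,X)$ to every
region $X\neq S$ of every tiled sphere $S$, subject to the following
condition. Whenever $X\subset A\subset S$ with $A$ a tiled disc,
$f(S,X)$ depends only on the pair $(A,X)$, up to isomorphisms which
may reverse the orientation. We then denote it by $f(A,X)$. For two
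local weights and $t>0$, we set
\begin{equation}
  \label{eq:form}
  \langle f,g\rangle:=\sum_S\frac{t^{|S|}Z(S)}{|\Aut S|}
  \sum_{X\cap Y=\emptyset}f(S,X)\,g(S,Y).
\end{equation}
The inner sum is over pairs of regions having no tile in common.

\begin{thm}
  \label{thm:rp}
  If $f$ is a local weight with $\langle|f|,|f|\rangle<\infty$, then
  $\langle f,f\rangle\geq0$.
\end{thm}

The proof consists in cutting $S$ between $X$ and $Y$. Call \emph{cut}
an ordered partition $(A,B)$ of the tiles of $S$ into two regions. By
planar duality, the sides separating $A$ from $B$ form a simple cycle,
of even length $2k$, and $A$ and $B$ are tiled discs.

Give independent exponential lengths of mean one to the links of the
tile graph. If $X\subset A$ and $Y\subset B$, let $\alpha_i$ be the
resulting distance, \emph{within $A$}, from $X$ to the tile of $A$
along the $i$-th side of the cycle. Define $\beta_i$ in the same way
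from $B$ and $Y$. The vectors $\alpha$ and $\beta$ are independent,
and their laws depend only on $(A,X)$ and $(B,Y)$ respectively.

\begin{lem}
  \label{lem:vor}
  For any two disjoint regions $X,Y$ of $S$, we have
  \begin{equation}
    \label{eq:unity}
    \sum_{\substack{\text{cuts }(A,B)\\X\subset A,\ Y\subset B}}
    \E\prod_{i=1}^{2k}e^{-|\alpha_i-\beta_i|}=1.
  \end{equation}
\end{lem}

\begin{proof}
  Almost surely, every tile is strictly closer to one of $X$, $Y$ than
  to the other. The two Voronoi cells are connected, since a shortest
  path from a tile to the nearer region stays in its cell. They thus
  form a cut.

  Fix a cut $(A,B)$ as in~\eqref{eq:unity}, and let $\tau_i$ be the
  length of the link crossing its $i$-th side. We claim that $(A,B)$
  is the Voronoi cut if and only if $\tau_i>|\alpha_i-\beta_i|$ for
  all $i$. If it is, then $\alpha_i$ and $\beta_i$ are distances in
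  the whole graph, and the definition of the cells gives
  $\alpha_i<\tau_i+\beta_i$ and $\beta_i<\tau_i+\alpha_i$.

  Conversely, assume these inequalities. Let $F$ be the distance to
  $X$ within $A$ on the tiles of $A$, and the distance to $Y$ within
  $B$ on the tiles of $B$. Along each link, $F$ varies by at most the
  length of the link, and by strictly less if the link crosses the
  cut. Any path from $Y$ to a tile $e$ of $A$ therefore has length
  greater than $F(e)$, so $e$ is closer to $X$. The same holds with
  the roles exchanged, and the claim follows.

  Since the $\tau_i$ are independent of $(\alpha,\beta)$, the summand
  in~\eqref{eq:unity} is the probability that $(A,B)$ is the Voronoi
  cut.
\end{proof}

Let $\mathcal D_k$ be the set of tiled discs of perimeter $2k$, rooted
at a primal boundary vertex. For $A,B\in\mathcal D_k$, let $A\#B$ be
the sphere obtained by gluing $A$ to the mirror image of $B$, root to
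root.

\begin{lem}
  \label{lem:gram}
  For each $k$, there is a map $v$ from $\mathcal D_k$ to a Euclidean
  space such that $Z(A\#B)=v(A)\cdot v(B)$.
\end{lem}

\begin{proof}
  A configuration of arcs in $A$ forms some closed loops, and a
  noncrossing pairing $\pi$ of the $2k$ boundary sides. Let $Z_\pi(A)$
  be the total weight of the configurations inducing $\pi$, with a
  weight $\delta$ per closed loop. Then
  \begin{equation}
    Z(A\#B)=\sum_{\pi,\pi'}Z_\pi(A)\,\delta^{\ell(\pi,\pi')}\,Z_{\pi'}(B),
  \end{equation}
  where $\ell(\pi,\pi')$ is the number of loops formed by $\pi$ and
  the mirror image of $\pi'$. The matrix $(\delta^{\ell(\pi,\pi')})$
  is the Gram matrix of the Markov trace on the Temperley--Lieb
  algebra. By~\cite{Jones}, it is positive semidefinite when
  $\delta=2\cos\frac\pi{m+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rp}]
  Insert~\eqref{eq:unity} into~\eqref{eq:form}. Tiled spheres endowed
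  with a cut of length $2k$, and with one of the $k$ primal vertices
  of that cut, have no automorphisms and are in bijection with
  $\mathcal D_k^2$. As $f$ is local and invariant under reflection, we
  get
  \begin{equation}
    \langle f,f\rangle=\sum_{k\geq1}\frac1k\sum_{A,B\in\mathcal D_k}
    t^{|A|+|B|}\,v(A)\cdot v(B)\sum_{\substack{X\subset A\\Y\subset B}}
    f(A,X)f(B,Y)\,\E\prod_{i=1}^{2k}e^{-|\alpha_i-\beta_i|}.
  \end{equation}
  This series converges absolutely, so it is the limit as $N\to\infty$
  of its restriction to $|A|,|B|\leq N$. Using
  $e^{-|s|}=\int_{\mathbb R}e^{\mathrm i\theta
    s}\frac{d\theta}{\pi(1+\theta^2)}$ and the independence of
  $\alpha$ and $\beta$, the restricted sum equals
  \begin{equation}
    \sum_{k\geq1}\frac1k\int_{\mathbb R^{2k}}\Bigg\|
    \sum_{\substack{A\in\mathcal D_k\\|A|\leq N}}\sum_{X\subset A}
    t^{|A|}f(A,X)\,\E\big[e^{\mathrm i\theta\cdot\alpha}\big]\,v(A)\Bigg\|^2
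    \prod_{i=1}^{2k}\frac{d\theta_i}{\pi(1+\theta_i^2)},
  \end{equation}
  which is nonnegative.
\end{proof}

The graph distance enters through the choice of the regions. Let $V_0$
be a nonempty set of primal vertices, connected in the map. For
$r\geq0$, let $X_r(V_0)$ be the set of tiles having a primal corner at
graph distance at most $r$ from $V_0$. It is a region, since the tiles
around a vertex form a region and adjacent vertices share a tile. For
two such sets,
\begin{equation}
  \label{eq:hankel}
  X_r(V_0)\cap X_s(V_1)=\emptyset
  \quad\Longleftrightarrow\quad d(V_0,V_1)\geq r+s+2.
\end{equation}
Moreover, $X_r(V_0)$ is contained in a tiled disc $A\subset S$ if and
only if $V_0\subset A$ and no boundary vertex of $A$ can be reached
from $V_0$ by at most $r$ edges of $A$. In that case $X_r(V_0)$ is
determined by $A$ and $V_0$.

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
  Let $f_r(S,X)$ be the number of vertices $x$ with $X_r(\{x\})=X$. We
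  have just seen that $f_r$ is a local weight and that
  $\langle f_r,f_s\rangle=G_{r+s}$. By Theorem~\ref{thm:rp}, the
  Hankel matrix $(G_{r+s})$ is positive semidefinite. Hamburger's
  theorem provides a measure $\nu$ on $\mathbb R$, which is supported
  in $[-1,1]$ because $(G_r)$ is bounded.
\end{proof}

\begin{rem}
  For the Ising model, Lemma~\ref{lem:gram} is immediate
  from~\eqref{eq:ising}. The coordinates of $v(A)$ are the partition
  functions of $A$ for all boundary words in $\{\circ,\bullet\}^k$,
  with a weight $2^{-1/4}$ per boundary vertex. The same argument
  proves Theorems~\ref{thm:moment} and~\ref{thm:rp} at any temperature
  and in any magnetic field.
\end{rem}

\begin{rem}
  For $m=2$, Theorem~\ref{thm:moment} can be checked on the two-point
  function of general maps~\cite{BFG}. For a certain $x=x(t)\in(0,1)$,
  we have
  \begin{equation}
    G_r=\log\frac{(1-x^{r+3})^2}{(1-x^{r+2})(1-x^{r+4})}
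    =\sum_{k\geq1}\frac{x^{2k}(1-x^k)^2}k\,(x^k)^r.
  \end{equation}
\end{rem}

\section{The distance between two self-avoiding loops}
\label{sec:loops}

A \emph{probe} on a Riemann sphere is a triple $(U,x,x')$, where $U$
is a Jordan domain and $x,x'$ are points of $U$ at distance at least
$1$ for the hyperbolic metric of $U$ (with curvature $-1$). We denote
by $K$ the hyperbolic segment from $x$ to $x'$. The two points serve
to make the loop measure finite, by a condition which only involves
the inside of the loop.

Indeed, let $\mathcal U$ be the set of domains $U\subset\hat\C$ such
that $(U,0,1)$ is a probe and $\infty\notin\ov U$. The mass
$c_0:=W(\mathcal U)$ is finite by Lemma~\ref{lem:brown} below. It is
positive by affine invariance, since every bounded Jordan domain forms
a probe with some pair of rational points. By Möbius invariance, for
any distinct points $x,x',y$, the restriction of $W/c_0$ to
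\[
  \{U:(U,x,x')\text{ is a probe and }y\notin\ov U\}
\]
is a probability measure, which we denote by $W_{x,x',y}$.

On a sphere with an atomless probability measure, we sample a
\emph{random pair of probes} as follows. Take four independent points
$x,x',y,y'$. Then take $U$ and $U'$ independently, with laws
$W_{x,x',y}$ and $W_{y,y',x}$. On the quantum sphere, we set
\begin{equation}
  \Delta_\infty:=D(\ov U,\ov{U'}),\qquad R_\infty:=D(K,\partial U),\qquad
  R'_\infty:=D(K',\partial U').
\end{equation}
The last two variables are positive. We use them as units of length,
which spares us any information on the sequence $a_n$.

\begin{prop}
  \label{prop:lower}
  We have $\E[R_\infty/\Delta_\infty;\ \Delta_\infty>0]=\infty$.
\end{prop}

We first work on a tiled sphere $S$. For a connected closed set $F$,
let $V(F)$ be the set of primal corners of the tiles which meet $F$.
It is connected in the map. Set
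\begin{equation}
  \Delta:=d(V(\ov U),V(\ov{U'})),\quad R:=d(V(K),V(\partial U)),\quad
  R':=d(V(K'),V(\partial U')).
\end{equation}
For $t<t_c$, let $\PP_t$ be the law obtained by choosing $n$ with
probability proportional to $n^3Z_nt^n$, then $S_n$, then a random
pair of probes for its normalized area measure.

\begin{lem}
  \label{lem:mono}
  For every interval $I$, the sequence
  \begin{equation}
    p_i:=\PP_t\big(R\in I,\ R'\in I,\ \Delta\in\{2i+2,2i+3\}\big),\qquad i\geq0,
  \end{equation}
  is nonincreasing.
\end{lem}

\begin{proof}
  Endow the probes of $S$ with the measure $W(dU)\,dx\,dx'$, where
  $dx$ is the area measure. For a region $X\neq S$, let $f_r(S,X)$ be
  the mass of the probes such that $R\in I$ and $X_r(V(\ov U))=X$. It
  is at most $c_0|S|^2$, as these probes avoid a fixed point.

  Let us check that $f_r$ is a local weight. Let $A\supset X$ be a
  tiled disc. If $X_r(V(\ov U))=X$, then $\ov U$ lies in the interior
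  of $A$. By conformal restriction, the measure on such probes depends
  only on $A$, and it is invariant under reflection. As noted
  after~\eqref{eq:hankel}, the condition $X_r(V(\ov U))=X$ can be read
  in $A$. Finally, if a vertex of $V(\ov U)$ is not in
  $V(\partial U)$, then all the tiles around it lie in $U$. Hence a
  shortest path from $V(K)$ to $V(\partial U)$ only uses tiles
  contained in $U$, and $R$ can be read in $A$ too.

  When $\Delta\geq2$, the closures of $U$ and $U'$ are disjoint, so
  that $y\notin\ov U$ and $x\notin\ov{U'}$. A map with $n$ edges has
  $2n/|\Aut|$ rootings. Therefore, by~\eqref{eq:hankel},
  \begin{equation}
    \langle f_r,f_s\rangle=\Big(\frac{c_0^2}2\sum_{n}n^3Z_nt^n\Big)\,
    \PP_t\big(R\in I,\ R'\in I,\ \Delta\geq r+s+2\big).
  \end{equation}
  Theorem~\ref{thm:rp}, applied to $f_i-f_{i+2}$, gives
  $p_i-p_{i+1}\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
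  Fix $L>2$ and $0<\varepsilon\leq1/(6L)$. For $T\geq5/\varepsilon$,
  apply Lemma~\ref{lem:mono} with $I=[T,L^2T]$. Let $E_T$ be the event
  that $R$ and $R'$ belong to $I$, and let
  $J:=\lceil\varepsilon T\rceil$. The indices $J\leq i<2J$ correspond
  to values of $\Delta$ in $[2\varepsilon T,5\varepsilon T]$. The
  values of $\Delta$ in $[T/L,L^3T]$ correspond to at most $L^3T$
  indices, all at least $2J$. Comparing with $p_{2J}$, we get
  \begin{equation}
    \PP_t\big(E_T,\ 2\varepsilon T\leq\Delta\leq5\varepsilon T\big)
    \geq\frac{\varepsilon}{L^3}\,\PP_t\big(E_T,\ T/L\leq\Delta\leq L^3T\big).
  \end{equation}

  We integrate this inequality against $dT/T$ over
  $T\geq5/\varepsilon$. The event on the left implies
  $2\varepsilon L^{-2}\leq\Delta/R\leq5\varepsilon$, and it occurs for
  a set of $T$ of measure at most $2\log L$. If $R'/R$ and $\Delta/R$
  lie in $(1/L,L)$ and $R\geq5L^2/\varepsilon$, then the event on the
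  right occurs for all $T\in[\max(R,R')/L^2,\min(R,R')]$, a set of
  measure at least $\log L$. Hence
  \begin{equation}
    \label{eq:scalefree}
    \PP_t\Big(\frac{2\varepsilon}{L^2}\leq\frac\Delta R\leq5\varepsilon\Big)
    \geq\frac{\varepsilon}{2L^3}\,
    \PP_t\Big(\frac{R'}R,\frac\Delta R\in\Big(\frac1L,L\Big),\ R\geq\frac{5L^2}\varepsilon\Big).
  \end{equation}

  We now let $t\uparrow t_c$. By~\eqref{eq:Zn}, the series
  $\sum n^3Z_nt_c^n$ diverges, so $n\to\infty$ in probability. In the
  coupling of Theorem~\ref{thm:oai}, we may choose the four points on
  $S_n$ so that their images converge to four independent samples of
  $\mu$. We may then realize $U$ and $U'$ as the images of two fixed
  samples of $W_{0,1,\infty}$ under convergent sequences of Möbius
  maps. By Theorem~\ref{thm:oai} and Lemma~\ref{lem:mesh}, it follows
  that $(\Delta,R,R')/a_n$ converges in law to
  $(\Delta_\infty,R_\infty,R'_\infty)$. In particular $R\to\infty$ in
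  probability. The event on the left of~\eqref{eq:scalefree} is closed
  and the conditions on the ratios on the right are open, so
  \begin{equation}
    \label{eq:limit}
    \PP\Big(0<\frac{\Delta_\infty}{R_\infty}\leq5\varepsilon\Big)
    \geq\frac{\varepsilon}{2L^3}\,
    \PP\Big(\frac{R'_\infty}{R_\infty},\frac{\Delta_\infty}{R_\infty}\in\Big(\frac1L,L\Big)\Big).
  \end{equation}

  We have $\PP(\Delta_\infty>0)>0$, because $\mu$ has full support,
  and $U$ and $U'$ are small with high probability when $x'$ is close
  to $x$ and $y'$ is close to $y$. We can thus fix $L$ such that the
  probability on the right of~\eqref{eq:limit} is positive. If the
  expectation in the statement were finite, the left-hand side would
  be $o(\varepsilon)$ as $\varepsilon\to0$, a contradiction.
\end{proof}

\section{Estimates near a pinch point}
\label{sec:pinch}

Theorem~\ref{thm:main} follows at once from
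Proposition~\ref{prop:lower} and from the next statement.

\begin{prop}
  \label{prop:upper}
  If $\xi Q+\xi^2/2<11/12$, then
  $\E[R_\infty/\Delta_\infty;\ \Delta_\infty>0]<\infty$.
\end{prop}

We start with the Euclidean estimates. Let $\mathcal U'$ be the set of
Jordan domains $U'$ with $\infty\in U'$ and $0\notin\ov{U'}$. The
hyperbolic distance from $0$ to $1$ in $B(0,3)$ is $\log2<1$.
Therefore no domain of $\mathcal U$ contains $B(0,3)$, and the
boundary of such a domain meets $B(0,3)$.

\begin{lem}
  \label{lem:brown}
  For every $\eta>0$, there is a constant $C$ such that the following
  bounds hold.
  \begin{enumerate}
  \item[(a)] For $\rho\geq1$, we have
    $W\{U\in\mathcal U:U\not\subset B(0,\rho)\}\leq
    C\rho^{-1/4+\eta}$. In particular $W(\mathcal U)<\infty$.
  \item[(b)] For $z\in\C$ and $r\leq|z|_+/64$, the $W\otimes W$-mass
    of the pairs $(U,U')\in\mathcal U\times\mathcal U'$ which have
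    disjoint closures, and whose boundaries both meet $B(z,r)$, is at
    most $C\,|z|_+^{-1/4+\eta}\,(r/|z|_+)^{35/12-\eta}$.
  \end{enumerate}
\end{lem}

\begin{proof}
  We use the usual decomposition of Brownian loops into excursions.
  Consider circles $\Gamma=\partial B(z,r)$ and
  $\Gamma'=\partial B(z,\rho)$ with $\rho\geq16r$. A \emph{round trip}
  is a Brownian path started on $\Gamma$, run until it hits $\Gamma'$
  (its \emph{outward part}), and then until it returns to $\Gamma$.
  The restriction of $\Lambda$ to the loops meeting both circles is
  $\sum_{N\geq1}\Lambda_N/N$. Here $\Lambda_N$ is the measure of $N$
  successive round trips from a uniform point of $\Gamma$, with the
  density of the final point evaluated at the initial one. It is
  invariant under cyclic shifts of the trips.

  Seen from outside $B(z,2r)$, harmonic measure on $\Gamma$ has
  density at most $3$ with respect to the uniform law. Hence, up to
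  any stopping time in the last trip at which the outward part is
  complete and the path is outside $B(z,2r)$, the measure $\Lambda_N$
  is at most $3$ times the law of Brownian motion. Also, whatever its
  starting point, an outward part contains a closed curve separating
  $\Gamma$ from $\Gamma'$ with probability at least some constant
  $c_1>0$.

  (a) The domain $U$ is bounded by the outer boundary of a Brownian
  loop $\lambda$. This loop has diameter at least $1$, meets $B(0,3)$,
  and does not disconnect $B(0,3)$ from infinity. For $\rho\geq48$,
  take $z=0$ and $r=3$. Each outward part fails to disconnect with a
  probability $\kappa\leq\min(1-c_1,C\rho^{-1/4+\eta})$,
  by~\eqref{eq:disc}. The mass to be bounded is thus at most
  $3\sum_N\kappa^N/N\leq C\kappa$. The loops of diameter at least $1$
  contained in $B(0,48)$ have finite mass, which settles the case
  $\rho<48$.

  (b) By Möbius invariance, $U$ and $U'$ come from Brownian loops with
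  $\partial U\subset\lambda\subset\ov U$ and
  $\partial U'\subset\lambda'\subset\ov{U'}$. These loops are
  disjoint. Take $\rho=|z|_+/4$. The disc $B(z,\rho)$ does not contain
  both $0$ and $1$, while $\partial U$ and $\partial U'$ surround both
  points. So each loop meets $\Gamma$ and $\Gamma'$, and consequently
  neither contains a closed curve separating these circles.

  Let $\mathsf B$ be the law of a Brownian path started uniformly on
  $\partial B(z,\rho/2)$ and stopped on $\partial B(z,2r)$. We extract
  two such paths from $\lambda$. Assume first that $|z|\geq100$. Some
  trip of $\lambda$ visits $B(0,3)$, and at the cost of a factor $N$
  we may assume that it is the first one. We follow the path in order,
  using the strong Markov property.
  \begin{itemize}
  \item Take the first outward part after its last visit to $\Gamma$,
    and reverse time. Once this path reaches $\partial B(z,\rho/2)$,
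    it is a Brownian motion from a uniform point, conditioned to hit
    $\Gamma$ before $\Gamma'$. It therefore contains a path $X_1$
    whose law is at most $\log_2(\rho/r)\,\mathsf B$.
  \item After hitting $\partial B(0,3)$, the path reaches
    $\partial B(0,|z|/2)$ without disconnecting $B(0,3)$ from
    infinity. This has conditional probability at most
    $C|z|^{-1/4+\eta}$.
  \item It then travels from $\partial B(z,\rho/2)$ to
    $\partial B(z,2r)$ along a path $X_2$, whose conditional law is at
    most $3\mathsf B$.
  \item None of the other $N-1$ outward parts separates $\Gamma$ from
    $\Gamma'$. This has conditional probability at most
    $(1-c_1)^{N-1}$.
  \end{itemize}
  Sum over $N$. For every nonnegative function $F$ of compact sets
  which is nonincreasing for inclusion, the integral of $F(\lambda)$
  over the loops considered is at most
  \[
    C\,|z|_+^{-1/4+\eta}\log(\rho/r)\int F(X_1\cup X_2)\,d\mathsf B^{\otimes2}.
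  \]
  For $|z|<100$ we obtain the same bound by omitting the second step.
  Omitting it also gives this bound for $\lambda'$, without the power
  of $|z|_+$. We apply the two bounds in turn to the indicator of
  $\lambda\cap\lambda'=\emptyset$, and conclude by~\eqref{eq:inter}
  and an inversion centred at $z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
  Embed the quantum sphere with $(x,x',y)=(0,1,\infty)$. By~(M1), the
  ratio $R_\infty/\Delta_\infty$ does not change when a constant is
  added to the field. By Proposition~\ref{prop:ahs}, we may compute it
  with the metric $D_{\tilde h}$, under a law whose density has all
  moments. From now on, distances refer to $D_{\tilde h}$ and $\E$ to
  the unweighted law. By Hölder's inequality, it suffices to show that
  $R_\infty$ has all positive moments, and that
  \begin{equation}
    \label{eq:goal}
    \E[\Delta_\infty^{-u};\ \Delta_\infty>0]<\infty\qquad\text{for some }u>1.
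  \end{equation}

  Both $K$ and $\partial U$ are continua of diameter at least $1$
  which meet $B(0,3)$. Each therefore contains a continuum of diameter
  at least $1/10$ lying in $B(0,4)$, at distance at least $1/5$ from
  $0$ and $1$. Consider the rectangles made of two adjacent squares of
  the grid $\frac1{100}\mathbb Z^2$ which lie in $B(0,5)$, at distance
  at least $1/10$ from $0$ and $1$. Choose a shortest lengthwise
  crossing of each. The union of these crossings connects the two
  continua, so $R_\infty$ is at most the sum of their lengths. As
  $\tilde h-h$ is bounded on these rectangles, this sum has all
  moments by~(M1) and~(M3).

  We turn to~\eqref{eq:goal}. Assume that $\Delta_\infty>0$, and pick
  $w\in\partial U$ at $D_{\tilde h}$-distance $\Delta_\infty$ from
  $\ov{U'}$. Let $j\geq0$ be such that $2^j\leq|w|_+<2^{j+1}$. Let $k$
  be the smallest integer, not less than $10$, such that $s:=2^{j-k}$
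  is at most the Euclidean distance from $w$ to $\partial U'$. Choose
  $z\in\frac s8\mathbb Z^2$ with $|z-w|\leq s/8$. Then
  \begin{equation}
    \Delta_\infty\geq Y(z,s):=D_{\tilde h}\big(\partial B(z,s/4),\partial B(z,s/2)\big).
  \end{equation}

  Given $j$ and $k$, there are at most $C4^k$ possible points $z$. If
  $k>10$, both $\partial U$ and $\partial U'$ meet $B(z,3s)$. Given
  the field, the law of $(U,U')$ is at most $c_0^{-2}$ times the
  restriction of $W\otimes W$ to $\mathcal U\times\mathcal U'$. We
  apply Lemma~\ref{lem:brown}(b) if $k>10$, and
  Lemma~\ref{lem:brown}(a) if $k=10$. The conditional probability of
  obtaining a given triple $(j,k,z)$ is thus at most
  \begin{equation}
    \label{eq:prob}
    C\,2^{-j(1/4-\eta)}\,2^{-k(35/12-\eta)}.
  \end{equation}

  By~\eqref{eq:htilde}, we have
  $\tilde h\geq h-(2Q-\gamma)\log|\cdot|_+-\gamma\log2$. Hence,
  by~(M1)--(M3),
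  \[
    Y(z,s)\geq 2^{-j\xi(2Q-\gamma)}\,s^{\xi Q}\,e^{\xi h_s(z)}\,Y_0,
  \]
  where $Y_0$ has a fixed law with all negative moments. The variance
  of $h_s(z)$ is $(j+k)\log2+O(1)$. Hölder's inequality gives
  \begin{equation}
    \label{eq:field}
    \E\big[Y(z,s)^{-u}\big]\leq
    C\,2^{k(u\xi Q+u^2\xi^2/2+\eta)}\,2^{j(u\xi(Q-\gamma)+u^2\xi^2/2+\eta)}.
  \end{equation}

  Multiply~\eqref{eq:prob} by~\eqref{eq:field} and sum over $(j,k,z)$.
  The sum converges for $u$ close to $1$ and $\eta$ small, provided
  that
  \begin{equation}
    \xi Q+\frac{\xi^2}2<\frac{35}{12}-2\qquad\text{and}\qquad
    \xi(Q-\gamma)+\frac{\xi^2}2<\frac14.
  \end{equation}
  The first condition is our hypothesis. It means that $\xi<b$, where
  $b$ is the positive root of $bQ+b^2/2=11/12$. Since $m\geq2$, we
  have $4/\sqrt6\leq\gamma<Q\leq5/\sqrt6$, and so $b\geq1/\sqrt6$.
  Thus $\xi(Q-\gamma)+\xi^2/2<11/12-b\gamma\leq1/4$, which is the
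  second condition.
\end{proof}

This establishes Theorem~\ref{thm:main}, the second inequality
in~\eqref{eq:main} being $d_\gamma\leq\gamma/b$.

\begin{proof}[Proof of Corollary~\ref{cor:wat}]
  The two bounds are the cases $m=3$ and $m=5$ of
  Theorem~\ref{thm:main}. For any $\gamma\in(0,2]$, define $Q$ and
  $\xi$ as in~\eqref{eq:param}, and set $\chi:=1-\xi Q$. Watabiki's
  formula is equivalent to $\chi=\xi^2$. The parameter $\xi$ increases
  with $\gamma$~\cite{DG}. Writing $\xi_0,\chi_0$ for the values at
  $\sqrt3$, we have by~\cite[Corollary~2.2]{GP}
  \begin{equation}
    \label{eq:gp}
    \chi-\chi_0\leq(\xi-\xi_0)\left(\sqrt{2+2\chi+\xi^2}-\xi\right),
    \qquad\gamma\geq\sqrt3.
  \end{equation}
  Theorem~\ref{thm:main} gives
  $\xi_0\geq b=(\sqrt{71}-7)/\sqrt{12}=0.41169\ldots$, and hence
  $\chi_0\leq\frac1{12}+\frac{b^2}2$.

  Suppose that $\chi=\xi^2$ for some $\gamma\in[\sqrt3,2]$. Since
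  $Q\geq2$, we have $b\leq\xi\leq\sqrt2-1$, and the last factor
  in~\eqref{eq:gp} is less than $1.18$. Using
  $\xi^2\geq b^2+2b(\xi-b)$, we find
  \[
    0.0014<\frac{b^2}2-\frac1{12}\leq(1.18-2b)(\xi-b)<0.001,
  \]
  which is absurd. So $d_\gamma\neq d_\gamma^{\mathrm W}$ on
  $[\sqrt3,2]$. By continuity, the difference keeps the sign that it
  has at $\sqrt3$.
\end{proof}

\section{Conclusion}
\label{sec:conc}

Summing over all boundary conditions along a Voronoi interface turns
the generating function of maps with two marked regions into a sum of
squares. Tested on self-avoiding loops, this identity bounds the
dimension of every unitary minimal model of LQG, and rules out
Watabiki's formula for the Ising and Potts models.

Several questions remain. First, every local way of marking a region
yields an inequality on $d_\gamma$, and we have no reason to believe
that self-avoiding loops are optimal when $m\geq3$. The exact value of
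$d_{\sqrt3}$ is still unknown, and a lower bound close
to~\eqref{eq:main} would be very desirable.

Second, unitarity is used only in Lemma~\ref{lem:gram}, whose proof
breaks down for the other values of $\delta\in(0,2)$. We do not know
whether~\eqref{eq:main} holds for all $\gamma\in(0,2)$.

Finally, the measure $\nu$ of Theorem~\ref{thm:moment} is the spectral
measure of a self-adjoint transfer operator for the graph distance. In
pure gravity its atoms form a geometric progression. It would be
interesting to know whether the exact formulas for mixed and
alternating boundaries say something about this spectrum in the Ising
case.

\appendix

\section{The size of the embedded tiles}
\label{sec:mesh}

We prove Lemma~\ref{lem:mesh}. Identify $\hat\C$ with the unit sphere.
An atomless probability measure can be \emph{balanced}, that is, given
barycentre $0$, by a Möbius map. This map is unique up to rotation and
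depends continuously on the measure~\cite{DE}. We may therefore assume
that $\phi_n$ balances the area measure. Spherical distances between
points of a tiled sphere $S$ are then functions of $S$ alone. Call
\emph{span} of an edge the spherical distance between its endpoints.
By Theorem~\ref{thm:oai}, the largest span in $S_n$ tends to $0$ in
probability.

\paragraph{Interior points.}

Fix a compact subset $H$ of the open tile. We claim that, uniformly
over the tiles of $S_n$, the points of $H$ are at spherical distance
$o(1)$ from the primal corners, in probability.

Fix $\varepsilon,\rho>0$, and let $\varepsilon'>0$ be chosen below.
Let $\mathcal B_n$ be the set of rooted maps $S$ with $n$ edges such
that all spans are at most $\varepsilon'$, every spherical disc of
radius $\rho$ has normalized area at most $1/3$, and some tile $e$ has
a point $w\in H$ at distance at least $\varepsilon$ from one of its
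primal corners. As $\mu$ has no atoms, it suffices to show that
$\PP(S_n\in\mathcal B_n)\to0$.

For $S\in\mathcal B_n$, let $S'$ be obtained by subdividing the edge
of $e$ with a new vertex $v$. There is a homeomorphism $\psi:S\to S'$
which is the identity outside $e$, sends $w$ to $v$, and is
quasiconformal with a dilatation depending only on $H$. It preserves
normalized areas up to $O(1/n)$.

A sequence of uniformly quasiconformal homeomorphisms of the sphere
has a subsequence which converges either uniformly to a homeomorphism,
or locally uniformly to a constant away from one point. The second
case is excluded here, since the area of $S'$ is balanced and discs of
radius $\rho$ in $S$ have area at most $1/3$. So, for large $n$, all
the maps $\psi$ and $\psi^{-1}$ have a common modulus of continuity,
depending only on $H$ and $\rho$.

Consequently, some edge of $S'$ incident to $v$ has span at least
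$\varepsilon''=\varepsilon''(\varepsilon,H,\rho)>0$. We choose
$\varepsilon'$ so small that all edges not incident to $v$ have span
less than $\varepsilon''$. Then $v$, and hence $S$, can be recovered
from $S'$ up to two choices. Since $Z(S')\geq Z(S)$, we obtain
\begin{equation}
  \PP(S_n\in\mathcal B_n)\leq2\,\frac{Z_{n+1}}{Z_n}\,
  \PP(S_{n+1}\text{ has an edge of span at least }\varepsilon'').
\end{equation}
Now $(1+\delta)Z_n/Z_{n+1}$ is the probability that the root vertex of
$S_{n+1}$ has degree one. It has a positive limit, by the local
convergence of FK maps~\cite{Chen}. The claim follows.

\paragraph{Sides and corners.}

The law of $S_n$ is invariant under duality, which preserves the
surface and its area measure. The claim therefore holds for the dual
corners as well. Taking $H$ of area close to one, and using that $\mu$
has full support, we also see that the images of the vertices become
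dense in the sphere.

Remove from each tile the sectors of a fixed small flat radius around
its four corners. What remains is covered by a connected family of
boundedly many conformal discs of fixed size, whose doubles contain no
corner. On these doubles, $\phi_n$ omits an increasingly dense set. By
the theorems of Montel and Hurwitz, it is asymptotically constant on
each disc. Hence the truncated tiles are uniformly small, and they are
close to their four corners by the claim.

Finally, the sectors removed around a primal or dual vertex form a
Jordan domain, whose boundary lies in the truncated tiles at that
vertex. This boundary is therefore small. The domain contains only one
vertex, so by density it is the small side of its boundary. This
proves Lemma~\ref{lem:mesh}.

\end{document}
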